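\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fA}{\mathfrak{A}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\renewenvironment{proof}{\noindent{\bf Proof:}}{\mbox{}\hfill$\Box$\medskip}

\title{Hyperbolic groups satisfy the $L^p$-Baum-Connes conjecture with coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
Let a word-hyperbolic group $\Gamma$ act isometrically on an algebra $A$ of operators on a Banach space $E$. We show that, for every $p\in[1,\infty]$, the reduced crossed product formed on $\ell^p(\Gamma,E)$ has the same $K$-theory as $\ell^1(\Gamma,A)$. This proves the $L^p$-Baum-Connes conjecture with coefficients for all hyperbolic groups, including those with Property $(T)$. The comparison extends to iterated extensions of hyperbolic groups. Gaussian tensor products are used to let equivariant Kasparov theory act on the $K$-groups in question, and Lafforgue's homotopies of slow exponential growth then show that the $\gamma$-element acts as the identity.\\

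\noindent{\bf Keywords:} $L^p$-crossed products, Baum-Connes conjecture, word-hyperbolic groups, $\gamma$-element, Gaussian tensor products.\\

\noindent{\bf AMS Classification:} 19K35, 46L80, 47L10, 20F67.

\section{Introduction}

Let $\Gamma$ be a countable group acting on a $C^*$-algebra $A$. The Baum-Connes conjecture with coefficients \cite{BCH} describes the $K$-theory of the reduced crossed product by means of an assembly map. Lafforgue \cite{La1} factored this map as
\begin{equation}\label{factor}
K_*^{top}(\Gamma,A)\,\longrightarrow\,K_*(\ell^1(\Gamma,A))\,\longrightarrow\,K_*(A\rtimes_r\Gamma).
\end{equation}
The first arrow is bijective for a large class of groups, which contains the hyperbolic ones \cite{La1}, \cite{MY}. The second arrow compares an explicit norm with an operator norm, and most of the analysis is concentrated there.

Hilbert spaces are not needed to define the second arrow. Let $E$ be a Banach space and let $A\subset\cL(E)$ be a closed subalgebra on which $\Gamma$ acts by isometric automorphisms. For $1\leq p\leq\infty$ the algebraic crossed product acts on $\ell^p(\Gamma,E)$ by
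\begin{equation}\label{regular}
(au_g\,\xi)(y)\,=\,y(a)\,\xi(yg).
\end{equation}
We write $A\rtimes_p\Gamma$ for the norm closure of these operators. For $A=\C$ this is the algebra of $p$-pseudofunctions on $\Gamma$. The reduced $L^p$-crossed products of Phillips \cite{Ph1} are obtained by taking for $E$ a sufficiently large $L^p$-space. In every case there is a canonical homomorphism
\begin{equation}\label{compare}
K_*(\ell^1(\Gamma,A))\,\longrightarrow\,K_*(A\rtimes_p\Gamma).
\end{equation}
If $A$ is also a $C^*$-algebra, for instance $A=C_0(X)$, we call the composition of (\ref{compare}) with the first arrow of (\ref{factor}) the $L^p$-assembly map. By the $L^p$-Baum-Connes conjecture with coefficients we mean the assertion that this map is bijective.

An $L^p$-version of the conjecture was proposed by Kasparov and Yu in unpublished work motivated by hyperbolic groups (see the introduction of \cite{LY}). Chung \cite{Ch} formulated a version with coefficients in terms of localization algebras; we do not use that model here. The concrete problem behind both is whether the $K$-theory of $L^p$-crossed products depends on $p$ (see \cite{Ph2}, Problem 11.2, and the problems at the end of \cite{LY}).

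Some hypothesis on the group is unavoidable. The functor $\ell^1(\Gamma,-)$ preserves extensions, so the examples of Higson, Lafforgue and Skandalis \cite{HLS} show that (\ref{compare}) can fail to be bijective for $p=2$. See \cite{CN} for related examples with $p\neq 2$.

The known positive results are of three kinds. For $A=\C$, Liao and Yu \cite{LY} used rapid decay to prove independence of $p$ for a class of groups containing the hyperbolic ones. For nontrivial coefficients there are theorems under strong assumptions on the dynamics: Chung \cite{Ch} treats actions of finite dynamical complexity, which are amenable, and Austad, Ortega and Palmstr{\o}m \cite{AOP1}, \cite{AOP2} treat groupoids of polynomial or strongly subexponential growth. Finally there are results on $\ell^p$-Roe algebras, see \cite{WXYZ}. None of these covers a general action of a hyperbolic group on a compact space. For $p=2$ and $C^*$-coefficients, on the other hand, Lafforgue \cite{La2} has settled the conjecture for all hyperbolic groups.

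Our main result extends Lafforgue's theorem to all exponents and all Banach coefficients.

\begin{theorem}\label{main}
Let $\Gamma$ be a word-hyperbolic group. For every Banach space $E$, every closed subalgebra $A\subset\cL(E)$ with an isometric action of $\Gamma$, and every $p\in[1,\infty]$, the map (\ref{compare}) is an isomorphism.
\end{theorem}

In particular $K_*(A\rtimes_p\Gamma)$ depends neither on $p$ nor on the chosen isometric representation of $A$.

\begin{cor}\label{maincor}
Word-hyperbolic groups satisfy the $L^p$-Baum-Connes conjecture with coefficients. In particular, for every action of such a group $\Gamma$ on a second countable locally compact space $X$ and every $p\in[1,\infty]$,
$$
K_*^{top}(\Gamma,C_0(X))\,\simeq\,K_*(C_0(X)\rtimes_p\Gamma)\,\simeq\,K_*(C_0(X)\rtimes_r\Gamma).
$$
\end{cor}

The freedom in the choice of $E$ makes an induction possible.

\begin{theorem}\label{chain}
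Let $G=G_0\supset G_1\supset\dots\supset G_n$ be normal subgroups of a group $G$. Suppose that each $G_i/G_{i+1}$ is word-hyperbolic and that $G_n$ is finitely generated of subexponential growth. Then the conclusion of Theorem \ref{main} holds for $G$ and for all its subgroups.
\end{theorem}

This gives new cases even for $A=\C$. An example is $\Z^N\rtimes\Gamma$, where $\Gamma\subset GL_N(\Z)$ is a cocompact arithmetic lattice of $Sp(m,1)$, $m\geq 2$. This group has an infinite Kazhdan subgroup and does not have the rapid decay property.

The strategy comes from Puschnigg's paper \cite{Pu}. For an infinite hyperbolic group with Property $(T)$, Kasparov's element $\gamma$ differs from $1$, even after descent to $C^*_r\Gamma$ \cite{Sk}. Lafforgue joins the two elements through representations of arbitrarily small exponential growth. The insight of \cite{Pu} is that $\gamma$ therefore becomes the identity in a theory which accepts such representations and is continuous as their exponent tends to zero. The theory used there is local cyclic cohomology, and the homotopies enter through a smooth unconditional subalgebra of $C^*_r\Gamma$.

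No such subalgebra is available for general coefficients, and it is not clear at first how $\gamma$ should act on $K_*(A\rtimes_p\Gamma)$ at all. The difficulty of adapting the Dirac-dual Dirac method to this setting is noted in \cite{Ch}. We overcome it by tensoring $A\rtimes_p\Gamma$ with $C^*$-algebras, using Gaussian norms. These norms go back to Marcinkiewicz and Zygmund; see \cite{He} for convolution operators and \cite{vN} for the vector-valued theory. The resulting functor factors through $KK^\Gamma$, so that all Kasparov products can be taken among $C^*$-algebras. The continuity in the exponent follows from a spectral radius estimate, whose Hilbert space version is due to Higson and Lafforgue \cite{La3}. For earlier work on $\ell^1$-assembly maps with Banach coefficients see \cite{Par}.

\section{Graded algebras of operators}

It is convenient to work with graded algebras instead of crossed products. Groups are countable and vector spaces are complex. Algebraic tensor products are denoted by $\odot$.

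\begin{definition}
A {\bf $G$-graded operator algebra} on a Banach space $E$ is a family $(A_g)_{g\in G}$ of closed subspaces of $\cL(E)$ such that $A_gA_h\subset A_{gh}$. We write $\cA=\bigoplus_g A_g$ for the algebraic external direct sum. For $1\leq p\leq\infty$ this algebra acts on $\ell^p(G,E)$ by
\begin{equation}
(\Lambda(x)\xi)(y)\,=\,\sum_g x_g\,\xi(yg).
\end{equation}
We denote by $\ell^1(\cA)$ the completion of $\cA$ for the norm $\sum_g\|x_g\|$, and by $\cA_p$ its completion for the norm $\|\Lambda(x)\|$. The latter is called the {\bf regular completion}.
\end{definition}

If the subspaces $A_g$ are not closed we replace them by their closures, which does not change the completions. One has
\begin{equation}\label{ineq}
\max_g\|x_g\|\,\leq\,\|\Lambda(x)\|\,\leq\,\sum_g\|x_g\|,
\end{equation}
so there is a contractive homomorphism $\ell^1(\cA)\to\cA_p$ with dense range.

\begin{lemma}\label{crossed}
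Let $G$ act isometrically on a closed subalgebra $A\subset\cL(E)$. Let $A_g=Au_g$ be the space of operators (\ref{regular}) on $\ell^p(G,E)$. Then $\ell^1(\cA)=\ell^1(G,A)$ and $\cA_p=A\rtimes_pG$.
\end{lemma}

\begin{proof}
The first assertion holds because $\|au_g\|=\|a\|$. For $x=\sum a_gu_g$, the operator $\Lambda(x)$ acts on $\ell^p(G\times G,E)$ by
$$
(\Lambda(x)\xi)(z,y)\,=\,\sum_g y(a_g)\,\xi(zg,yg).
$$
It preserves the level sets of $(z,y)\mapsto zy^{-1}$ and acts on each of them by (\ref{regular}).
\end{proof}

\begin{definition}
A group $G$ has {\bf property (B)} if $\ell^1(\cA)\to\cA_p$ induces an isomorphism in $K$-theory for all $G$-graded operator algebras, on all Banach spaces, and for all $p\in[1,\infty]$.
\end{definition}

\begin{lemma}\label{elementary}
\begin{itemize}
\item[a)] It suffices to verify property (B) for $p<\infty$.
\item[b)] Property (B) passes to subgroups.
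\item[c)] Finitely generated groups of subexponential growth have property (B).
\end{itemize}
\end{lemma}

\begin{proof}
a) The operator $\Lambda(x)$ has the same norm on $\ell^\infty(G,E)$ as on $c_0(G,E)$. Its transpose on $\ell^1(G,E^*)$ is $\Lambda(x')$, where $x'_g=(x_{g^{-1}})^t$. The spaces $A'_g=(A_{g^{-1}})^t$ form a graded operator algebra on $E^*$, and $x\mapsto x'$ identifies $\ell^1(\cA)\to\cA_\infty$ with the opposite of $\ell^1(\cA')\to\cA'_1$. A Banach algebra and its opposite have naturally isomorphic $K$-theory.

b) Extend a grading by a subgroup to $G$ by zero. Then $\Lambda(x)$ preserves the left cosets of the subgroup, so both norms are unchanged.

c) If $x\in M_n(\cA)$ is supported in the ball of radius $r$, then $x^k$ is supported in the ball of radius $kr$. By (\ref{ineq}) and subexponential growth, $x$ has the same spectral radius in both completions. Suppose that $1+x$ is invertible over the unitization of $\cA_p$. Approximating its inverse, we find $y\in M_n(\cA)$ such that $(1+x)(1+y)-1$ and $(1+y)(1+x)-1$ have spectral radius less than $1$. So $1+x$ is invertible over the unitization of $\ell^1(\cA)$. Thus, for every $n$, the elements of $M_n(\cA)$ have the same spectrum in both completions. By a theorem of Nica \cite{Ni}, a homomorphism with dense range which preserves the spectra of all matrices over a dense subalgebra induces an isomorphism in $K$-theory.
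\end{proof}

In Sections 3 to 6 we fix a $G$-graded operator algebra $\cA$ on $E$ and an exponent $p<\infty$. The letter $\fA$ stands for either of the completions $\ell^1(\cA)$ and $\cA_p$.

We shall often use the continuity of $K$-theory in the following form. If a Banach algebra is the closure of an increasing sequence of closed subalgebras, then its $K$-theory is the direct limit of theirs.

\section{Gaussian tensor products}

Let $\zeta_1,\zeta_2,\dots$ be independent, identically distributed, rotation invariant complex Gaussian variables with $\mathbb{E}|\zeta_i|^p=1$. For a Hilbert space $H$, let $E_H$ be the completion of $E\odot H$ for the norm
\begin{equation}
\Big\|\sum_i e_i\otimes h_i\Big\|\,=\,\Big(\mathbb{E}\,\Big\|\sum_i\zeta_ie_i\Big\|^p\Big)^{1/p},\qquad (h_i)\ \text{orthonormal}.
\end{equation}
This is well defined because the law of $(\zeta_1,\dots,\zeta_n)$ is invariant under the unitary group. Note that $E_\C=E$. The following facts are standard \cite{vN}.

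\begin{lemma}\label{gauss}
\begin{itemize}
\item[a)] For $a\in\cL(E)$ and $T\in\cL(H,H')$, the operator $a\otimes T:E_H\to E_{H'}$ has norm at most $\|a\|\,\|T\|$.
\item[b)] There is a canonical isometry $\ell^p(G,E_H)=\ell^p(G,E)_H$.
\end{itemize}
\end{lemma}

\begin{proof}
The estimate for $a\otimes 1$ is clear. For $1\otimes T$ we may assume that $H=H'$ is finite dimensional. A contraction is then a convex combination of unitaries, and unitaries act isometrically. Assertion b) is the interchange of $\mathbb{E}$ with the sum over $G$.
\end{proof}

Let $D$ be a separable $C^*$-algebra. Let $H_D$ be the direct sum of representatives of all unitary equivalence classes of $*$-representations of $D$ on separable Hilbert spaces. By Lemma \ref{gauss} the spaces $A_g\odot D$ act on $E_{H_D}$, where they form a $G$-graded operator algebra.

\begin{definition}
We denote by $\fA(D)$ the completion of this graded algebra which is of the same type as $\fA$.
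\end{definition}

If $H_D$ is replaced by any other representation of $D$, the resulting norm on $\cA\odot D$ is no larger. Indeed, finitely many vectors of a representation always lie in a separable subrepresentation, and the latter is a direct summand of $H_D$. Note also that $\|a\otimes d\|\leq\|a\|\,\|d\|$ for $a\in A_g$ and $d\in D$.

\begin{lemma}\label{tensor}
\begin{itemize}
\item[a)] A complete contraction $\psi:D\to D'$ induces a contraction $id\otimes\psi:\fA(D)\to\fA(D')$.
\item[b)] If $I$ is a closed ideal of $D$, then $\fA(I)\to\fA(D)$ is isometric.
\item[c)] $\fA(\C)=\fA$ isometrically.
\end{itemize}
\end{lemma}

\begin{proof}
a) View $\psi$ as a map into $\cL(H_{D'})$. By the Wittstock-Paulsen theorem (\cite{Pau}, Chapter 8) we have $\psi=v^*\varphi(-)w$ for a $*$-representation $\varphi$ of $D$ and contractions $v,w$. Hence
$$
(id\otimes\psi)(x_g)\,=\,(1\otimes v^*)\,(id\otimes\varphi)(x_g)\,(1\otimes w)
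$$
for every $g$. The two outer factors are contractions which do not depend on $g$. This gives the estimate for both norms.

b) Let $(e_n)$ be a contractive approximate unit of $I$. Apply a) to the maps $D\to I$, $d\mapsto e_nd$, which converge pointwise to the identity on $I$.

c) Up to a zero summand, a representation of $\C$ is the scalar one on some Hilbert space $H$. Under the isometry of Lemma \ref{gauss} b), the operator $\Lambda(x\otimes 1_H)$ becomes $\Lambda(x)\otimes 1_H$, whose norm is $\|\Lambda(x)\|$. Likewise $\|x_g\otimes 1_H\|=\|x_g\|$.
\end{proof}

\section{The action of equivariant Kasparov theory}

From now on we also fix a surjective homomorphism
\begin{equation}
G\,\longrightarrow\,\Gamma,\qquad g\,\mapsto\,\bar g.
\end{equation}
For Theorem \ref{main} alone the identity map would suffice. All $C^*$-algebras are separable, and $B\rtimes\Gamma$ denotes the full crossed product. Kasparov products are written as compositions.

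\begin{definition}
For a $\Gamma$-$C^*$-algebra $B$, let $\fA[B]$ be the closure in $\fA(B\rtimes\Gamma)$ of the subalgebra
\begin{equation}
\cA[B]\,=\,\bigoplus_{g\in G}A_g\odot Bu_{\bar g}.
\end{equation}
\end{definition}

By Lemma \ref{tensor} this is a functor of $B$.

\begin{lemma}\label{trivial}
If $\Gamma$ acts trivially on $D$, then $a\otimes d\mapsto a\otimes du_{\bar g}$, $a\in A_g$, extends to a natural isometric isomorphism $\fA(D)\simeq\fA[D]$. In particular $\fA[\C]\simeq\fA$.
\end{lemma}

\begin{proof}
A nondegenerate representation of $D\rtimes\Gamma$ consists of a representation $\varphi$ of $D$ and a unitary representation $U$ of $\Gamma$ commuting with it. Every nondegenerate $\varphi$ occurs, with $U$ trivial. It suffices to see that the norms do not depend on $U$. For the $\ell^1$-norm this holds because $1\otimes U_{\bar g}$ is an invertible isometry. For the regular norm, conjugation by the isometry $(W\xi)(y)=(1\otimes U_{\bar y})\xi(y)$ transforms the operator attached to $(\varphi,U)$ into the one attached to $(\varphi,1)$.
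\end{proof}

A functor on $\Gamma$-$C^*$-algebras is called {\bf stable} if it inverts the inclusions $B\otimes\cK(V_1)\to B\otimes\cK(V_2)$ for all nonzero separable unitary representations $V_1\subset V_2$ of $\Gamma$.

\begin{theorem}\label{universal} (Higson \cite{Hi}, Thomsen \cite{Th}, Meyer \cite{Me})
A homotopy invariant, split exact and stable functor from separable $\Gamma$-$C^*$-algebras to an additive category factors uniquely through $KK^\Gamma$.
\end{theorem}

A natural transformation between two such functors is automatically natural for $KK^\Gamma$-morphisms. To see this, apply the theorem to the corresponding functor with values in the category of arrows.

\begin{prop}\label{functor}
The functor $B\mapsto K_*(\fA[B])$ is homotopy invariant and stable, and it commutes with countable direct sums. An extension $0\to I\to B\to B/I\to 0$ with an equivariant completely positive contractive section gives rise to an extension of Banach algebras
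\begin{equation}\label{extension}
0\,\to\,\fA[I]\,\to\,\fA[B]\,\to\,\fA[B/I]\,\to\,0.
\end{equation}
In particular the functor is split exact and factors through $KK^\Gamma$.
\end{prop}

\begin{proof}
{\bf Homotopy invariance.} The evaluation maps $\fA[C([0,1],B)]\to\fA[B]$ are contractive. On elementary tensors they depend continuously on the point of evaluation, and hence they do so on all elements. They therefore induce the same map in $K$-theory.

{\bf Exactness.} Let $\pi$ be the quotient map and $\sigma$ the section. The map $bu_h\mapsto\sigma(b)u_h$ extends to a completely positive contraction of the full crossed products (see \cite{BEW}). By Lemma \ref{tensor} we obtain contractions $\pi_*$ and $\sigma_*$ with $\pi_*\sigma_*=id$, and $\fA[I]$ is a closed ideal of $\fA[B]$. If $\pi_*x=0$ and $x_n\in\cA[B]$ tends to $x$, then $x_n-\sigma_*\pi_*x_n$ lies in $\cA[I]$ and tends to $x$. So (\ref{extension}) is exact.

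{\bf Direct sums.} Finite sums are covered by split exactness. The algebra $\fA[\bigoplus_nB_n]$ is the closure of the increasing union of the closed subalgebras $\fA[B_1\oplus\dots\oplus B_n]$, and continuity applies.

{\bf Stability.} Let $U$ be a unitary representation on $V$. The isomorphism
$$
(B\otimes\cK(V))\rtimes\Gamma\,\simeq\,(B\rtimes\Gamma)\otimes\cK(V),\qquad (b\otimes k)u_h\,\mapsto\,bu_h\otimes kU_h,
$$
identifies $\fA[B\otimes\cK(V)]$ with the closure of $\cA[B]\odot\cK(V)$ in $\fA((B\rtimes\Gamma)\otimes\cK(V))$. This identification is compatible with inclusions of representations, and the latter algebra does not depend on $U$.

Choose an orthonormal basis of $V$, with matrix units $e_{ij}$. The maps $d\mapsto d\otimes e_{ij}$ and the matrix entry maps are complete contractions. By Lemma \ref{tensor}, the closure of $\cA[B]\odot M_n$ is thus isomorphic to $M_n(\fA[B])$. By continuity, every rank one projection induces an isomorphism $K_*(\fA[B])\to K_*(\fA[B\otimes\cK(V)])$. Taking a rank one projection in $\cK(V_1)$ and applying this to both $V_1$ and $V_2$ proves stability.
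\end{proof}

By Lemma \ref{trivial} and the case of the trivial group in Theorem \ref{universal}, the functor $D\mapsto K_*(\fA(D))$ factors through $KK$. This allows us to describe the action of $KK^\Gamma(\C,\C)$ on $K_*(\fA)=K_*(\fA[\C])$. Let
\begin{equation}
\delta:\,\fA\,\longrightarrow\,\fA(C^*\Gamma),\qquad\delta(x)\,=\,\sum_gx_g\otimes u_{\bar g},
\end{equation}
be the isometric homomorphism given by Lemma \ref{trivial}. For $z\in KK^\Gamma(\C,\C)$ let $\hat z\in KK(C^*\Gamma,\C)$ be the class of the same cycle, viewed as a Fredholm module over the full group $C^*$-algebra.

\begin{lemma}\label{formula}
The element $z$ acts on $K_*(\fA)$ as the composition
$$
K_*(\fA)\,\overset{\delta_*}{\longrightarrow}\,K_*(\fA(C^*\Gamma))\,\overset{\hat z_*}{\longrightarrow}\,K_*(\fA).
$$
\end{lemma}

\begin{proof}
The inclusions $\fA[B]\subset\fA(B\rtimes\Gamma)$ define a natural transformation of $K$-groups. Its target factors through $KK^\Gamma$ by means of Kasparov's descent $j$ \cite{Ka}. Naturality for $KK^\Gamma$-morphisms gives $\delta_*z_*=j(z)_*\delta_*$. Let $\varepsilon:C^*\Gamma\to\C$ be the trivial representation. Then $\varepsilon_*\delta_*=id$ and $\varepsilon\circ j(z)=\hat z$, and the claim follows.
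\end{proof}

We now compare the two completions. Write
\begin{equation}
\tau_B:\,K_*(\ell^1(\cA)[B])\,\longrightarrow\,K_*(\cA_p[B])
\end{equation}
for the natural map given by (\ref{ineq}).

\begin{prop}\label{induced}
Let $F\subset\Gamma$ be a finite subgroup whose preimage $N\subset G$ has property (B). If $B$ is induced from an $F$-$C^*$-algebra, then $\tau_B$ is an isomorphism.
\end{prop}

\begin{proof}
Let $t_1,t_2,\ldots\in G$ represent the cosets in $G/N=\Gamma/F$. The algebra $B$ is a direct sum of ideals $B_i$ indexed by these cosets and permuted accordingly. Let $e_i\in M(B)$ be the projection onto $B_i$. Then $e_iBu_{\bar g}e_j$ equals $B_iu_{\bar g}$ if $g\in t_iNt_j^{-1}$, and it is zero otherwise.

Fix $n$ and put $e=e_1+\dots+e_n$. The subalgebra $\cC^n=e\cA[B]e$ is graded by $N$, its component of degree $k$ being
\begin{equation}
C^n_k\,=\,\bigoplus_{i,j\leq n}A_{t_ikt_j^{-1}}\odot B_iu_{\bar t_i\bar k\bar t_j^{-1}}.
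\end{equation}
The spaces $C^n_k$ act on $E_H$, where $H=H_{B\rtimes\Gamma}$, and form an $N$-graded operator algebra there. So $\cC^n$ carries an $\ell^1$-norm and a regular norm with respect to $N$, besides the two norms with respect to $G$ which it inherits from $\cA[B]$. We claim that norms of the same type are equivalent.

Each $e_i$ acts as a contraction on $E_H$. Hence each of the four norms of $x\in\cC^n$ is equivalent to the maximum of the norms of the blocks $e_ixe_j$. So let $x$ be a single block, and let $x_k$ be its component of $G$-degree $t_ikt_j^{-1}$. Both $\ell^1$-norms equal $\sum_k\|x_k\|$. The regular operator with respect to $G$ is
$$
\xi\,\mapsto\,\Big(y\mapsto\sum_{k\in N}x_k\,\xi(yt_ikt_j^{-1})\Big).
$$
Up to composition with two right translations, this is $\xi\mapsto(y\mapsto\sum_kx_k\,\xi(yk))$. The latter is a direct sum, over $G/N$, of copies of the regular operator with respect to $N$. This proves the claim.

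Since $N$ has property (B), the map from the closure of $\cC^n$ in $\ell^1(\cA)[B]$ to its closure in $\cA_p[B]$ is an isomorphism in $K$-theory. The union of the $\cC^n$ is dense in both algebras, and we conclude by continuity.
\end{proof}

\section{Representations of slow growth\\ (after V. Lafforgue)}

In this section and the next, $\Gamma$ is word-hyperbolic. We denote by $|\cdot|$ its word length and by $d$ the left invariant word metric. Let $\gamma\in KK^\Gamma(\C,\C)$ be the element constructed by Kasparov and Skandalis \cite{KS}.

A class of objects of $KK^\Gamma$ is called localizing if it is closed under isomorphism, suspension and countable direct sums, and contains the third term of a mapping cone triangle as soon as it contains the other two.

\begin{theorem}\label{dirac} (Kasparov-Skandalis \cite{KS}, Meyer-Nest \cite{MN}, Sections 4 and 8)
The smallest localizing class containing all algebras induced from finite subgroups of $\Gamma$ contains an algebra $P$ for which there exist $\alpha\in KK^\Gamma(P,\C)$ and $\beta\in KK^\Gamma(\C,P)$ with
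\begin{equation}
\beta\circ\alpha=1_P,\qquad\alpha\circ\beta=\gamma.
\end{equation}
\end{theorem}

Let $s>0$. A {\bf cycle of exponent $s$} over $\C$ or $C[0,1]$ consists of a countably generated $\Z/2\Z$-graded Hilbert module, a representation $\rho$ of $\Gamma$ by even invertible adjointable operators with $\|\rho(h)\|=O(e^{s|h|})$, and an odd adjointable operator $T$ such that $T^2-1$ and all commutators $[T,\rho(h)]$ are compact. Cycles over $C[0,1]$ are called homotopies. Ordinary Kasparov cycles for $KK^\Gamma(\C,\C)$, with $\C$ acting unitally, are cycles of every exponent.

\begin{theorem}\label{lafforgue} (Lafforgue \cite{La2}, Th\'eor\`eme 1.3)
For every $s>0$, a Kasparov cycle representing $1-\gamma$ is homotopic to zero through cycles of exponent $s$.
\end{theorem}

We need to restate this in ordinary $KK$-theory. For $s>0$ and $C\geq 1$ let $L_{s,C}$ be the universal unital $C^*$-algebra generated by elements $v_h$, $h\in\Gamma$, subject to
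\begin{equation}
v_1=1,\qquad v_hv_{h'}=v_{hh'},\qquad\|v_h\|\leq Ce^{s|h|}.
\end{equation}
It is separable, and $v_h\mapsto u_h$ defines a $*$-homomorphism $q:L_{s,C}\to C^*\Gamma$.

\begin{cor}\label{vanish}
For every $s>0$ there exists $C$ such that
$$
\widehat{(1-\gamma)}\circ q\,=\,0\,\in\,KK(L_{s,C},\C).
$$
\end{cor}

\begin{proof}
Let $(\rho,T)$ be a cycle of exponent $s$. The operator $\Theta=1+T^*T$ is even, positive and invertible, and
$$
\Theta T-T^*\Theta\,=\,T^*(T^2-1)-(T^2-1)^*T
$$
is compact. Put $T'=\Theta^{1/2}T\Theta^{-1/2}$ and $\rho'=\Theta^{1/2}\rho\,\Theta^{-1/2}$. Then $(\rho',T')$ is again a cycle of exponent $s$, and $T'-T'^*$ is compact. Hence $T'$ commutes modulo compact operators with $\rho'(h)^*$ as well as with $\rho'(h)$. For $C$ large enough, $(\rho',T')$ is therefore a Kasparov module over $L_{s,C}$. The construction commutes with evaluation at points of $[0,1]$, so it takes homotopies to homotopies.

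It remains to identify the result when $(\rho,T)$ is a Kasparov cycle representing $1-\gamma$. In this case $\Theta-2$ is compact. Replacing $\Theta$ by $(1-t)\Theta+2t$, $t\in[0,1]$, gives a homotopy of Kasparov modules over $L_{s,C}$, for $C$ large, from $(\rho',T')$ to the pull-back of $(\rho,T)$ along $q$. Now apply Theorem \ref{lafforgue}.
\end{proof}

\section{The action of the $\gamma$-element}

In this section we prove

\begin{theorem}\label{gamma}
The element $\gamma$ acts as the identity on $K_*(\ell^1(\cA))$ and on $K_*(\cA_p)$.
\end{theorem}

The constant $C$ in Corollary \ref{vanish} is not controlled as $s$ tends to zero. We shall therefore work with spectral radii, in which it disappears. The geometric input is the following form of finite asymptotic dimension (compare \cite{Ro}).

\begin{lemma}\label{partition}
There is a constant $M$ with the following property. For every integer $r\geq 1$ there exists a map $c:\Gamma\to\Gamma$ such that $d(y,c(y))\leq 2r$ for all $y$, and such that $c$ takes at most $M$ values on each ball of radius $r$.
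\end{lemma}

\begin{proof}
Fix for every $y$ a geodesic from $1$ to $y$ in the Cayley graph. By hyperbolicity there is a constant $\kappa$ such that the points at distance $t$ from $1$ on the geodesics to $y$ and to $z$ are at most $\kappa$ apart whenever
$$
t\,\leq\,(y|z)\,=\,\tfrac12\big(|y|+|z|-d(y,z)\big).
$$
Put $t(y)=\max(0,\,r\lfloor|y|/r\rfloor-r)$ and let $c(y)$ be the vertex at distance $t(y)$ from $1$ on the geodesic to $y$. Then $d(y,c(y))\leq 2r$.

If $d(y,z)\leq r$, then $t(z)\leq\max(0,|z|-r)\leq(y|z)$. So $c(z)$ lies within distance $\kappa$ of the vertex at distance $t(z)$ from $1$ on the geodesic to $y$. The function $t$ takes at most three values on the ball of radius $r$ around $y$. We may thus take for $M$ three times the cardinality of a ball of radius $\kappa$.
\end{proof}

Say that $x\in\cA$ has {\bf width} at most $r$ if $x_g=0$ whenever $|\bar g|>r$. Consider the algebra homomorphism
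\begin{equation}
\delta_{s,C}:\,\cA\,\longrightarrow\,\fA(L_{s,C}),\qquad\delta_{s,C}(x)\,=\,\sum_gx_g\otimes v_{\bar g}.
\end{equation}
It is unbounded in general, and it satisfies $(id\otimes q)\circ\delta_{s,C}=\delta$ on $\cA$.

\begin{prop}\label{estimate}
Let $r\geq 1$ be an integer. If $x\in\cA$ has width at most $r$, then
\begin{equation}
\|\delta_{s,C}(x)\|_{\fA(L_{s,C})}\,\leq\,MC^2e^{5sr}\,\|x\|_{\fA}.
\end{equation}
\end{prop}

\begin{proof}
For the $\ell^1$-norm one even has the bound $Ce^{sr}\|x\|$. For the regular norm, take a unital representation of $L_{s,C}$ on a Hilbert space $H$ and let $\rho(h)$ be the action of $v_h$ on $E_H$. By Lemma \ref{gauss}, $\|\rho(h)\|\leq Ce^{s|h|}$. We have to estimate the operator
$$
(S\xi)(y)\,=\,\sum_g(x_g\otimes 1)\,\rho(\bar g)\,\xi(yg)
$$
on $\ell^p(G,E_H)$. For $h\in\Gamma$ and finitely supported $\xi$ put $(R_h\xi)(y)=\rho(h^{-1}\bar y)\,\xi(y)$. As $\rho$ commutes with the operators $x_g\otimes 1$, we have
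\begin{equation}\label{conj}
S\xi\,=\,R_h^{-1}\,\Lambda(x\otimes 1_H)\,R_h\,\xi.
\end{equation}
The middle factor has norm at most $\|x\|_\fA$ by Lemma \ref{tensor} c).

Let $c$ be as in Lemma \ref{partition}. Write a finitely supported $\xi$ as $\sum_h\xi_h$, where $\xi_h$ is its restriction to $\{y:c(\bar y)=h\}$. Then $d(\bar y,h)\leq 2r$ on the support of $\xi_h$, and $d(\bar y,h)\leq 3r$ on the support of $\Lambda(x\otimes 1_H)R_h\xi_h$. So (\ref{conj}) gives
$$
\|S\xi_h\|\,\leq\,Ce^{3sr}\cdot\|x\|_\fA\cdot Ce^{2sr}\,\|\xi_h\|.
$$
If $(S\xi_h)(y)\neq 0$, then $h$ is a value of $c$ on the ball of radius $r$ around $\bar y$. For each $y$ there are at most $M$ such $h$. Consequently
$$
\|S\xi\|^p\,\leq\,M^{p-1}\sum_h\|S\xi_h\|^p\,\leq\,M^{p-1}\big(C^2e^{5sr}\|x\|_\fA\big)^p\,\|\xi\|^p,
$$
which proves the assertion.
\end{proof}

Let $x\in M_n(\cA)$ have entries of width at most $r$. The entries of $x^k$ have width at most $kr$. Applying the proposition to them and taking $k$-th roots, we find for the spectral radii
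\begin{equation}\label{radius}
\mathrm{rad}\,(\delta_{s,C}(x))\,\leq\,e^{5sr}\,\mathrm{rad}\,(x).
\end{equation}
The right hand side is computed in $M_n(\fA)$ and does not depend on $C$.

\begin{prop}\label{lift}
For every $z\in K_*(\fA)$ there exists $s>0$ such that, for all $C\geq 1$, the class $\delta_*z$ lies in the image of
$$
q_*:\,K_*(\fA(L_{s,C}))\,\longrightarrow\,K_*(\fA(C^*\Gamma)).
$$
\end{prop}

\begin{proof}
We extend all homomorphisms to the unitizations.

A class $z\in K_1(\fA)$ is represented by an invertible $u\in 1+M_n(\fA)$, and by density we may take $u\in 1+M_n(\cA)$. Choose $w\in 1+M_n(\cA)$ so close to $u^{-1}$ that $1-uw$ and $1-wu$ have spectral radius less than $1/2$. Let $r$ bound the widths of their entries and choose $s$ with $e^{5sr}<2$. By (\ref{radius}), both $\delta_{s,C}(uw)$ and $\delta_{s,C}(wu)$ are invertible. So $\delta_{s,C}(u)$ is invertible, and its class is a preimage of $\delta_*z$.

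A class in $K_0(\fA)$ has the form $z=[e]-[e_0]$, where $e$ is an idempotent matrix over the unitization of $\fA$ and $e_0$ is its scalar part. Let $\chi$ be the characteristic function of the half-plane $\mathrm{Re}\,\lambda>1/2$. Choose $a\in e_0+M_n(\cA)$ so close to $e$ that $\mathrm{rad}\,(a^2-a)<1/8$ and that the idempotent $\chi(a)$ is similar to $e$. Let $r$ bound the widths of the entries of $a^2-a$ and choose $s$ with $e^{5sr}<2$. By (\ref{radius}), the element $b=\delta_{s,C}(a)$ satisfies $\mathrm{rad}\,(b^2-b)<1/4$. Its spectrum therefore avoids the line $\mathrm{Re}\,\lambda=1/2$. The idempotent $\chi(b)$ is mapped by $id\otimes q$ to $\chi(\delta(a))=\delta(\chi(a))$. Thus $[\chi(b)]-[e_0]$ is a preimage of $\delta_*z$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{gamma}:}
Let $z\in K_*(\fA)$. First choose $s$ as in Proposition \ref{lift}, and then choose $C$ as in Corollary \ref{vanish}. Write $\delta_*z=q_*w$. By Lemma \ref{formula},
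$$
(1-\gamma)_*z\,=\,\widehat{(1-\gamma)}_*\,q_*w\,=\,\big(\widehat{(1-\gamma)}\circ q\big)_*w\,=\,0.
$$
\mbox{}\hfill$\Box$

\section{The $L^p$-Baum-Connes conjecture holds for hyperbolic groups}

We can now prove the statement from which all results of the introduction follow.

\begin{theorem}\label{relative}
Let $G\to\Gamma$ be a surjective homomorphism onto a word-hyperbolic group. If the preimage of every finite subgroup of $\Gamma$ has property (B), then $G$ has property (B).
\end{theorem}

\begin{proof}
Let $\cA$ be a $G$-graded operator algebra. By Lemma \ref{elementary} a) we may assume $p<\infty$. Consider the class of all $\Gamma$-$C^*$-algebras $B$ for which $\tau_B$ is an isomorphism in both degrees.

By Proposition \ref{functor} this class is closed under $KK^\Gamma$-equivalence and countable direct sums. Cone and mapping cone extensions have equivariant completely positive contractive sections. The long exact sequences of (\ref{extension}) and the five lemma therefore show that the class is localizing. By Proposition \ref{induced} it contains all algebras induced from finite subgroups. So it contains the algebra $P$ of Theorem \ref{dirac}.

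Now consider the commutative diagram
\begin{equation}
\begin{array}{ccc}
K_*(\ell^1(\cA)[P]) & \overset{\tau_P}{\longrightarrow} & K_*(\cA_p[P])\\[2mm]
\alpha_*\downarrow & & \downarrow\alpha_*\\[2mm]
K_*(\ell^1(\cA)) & \overset{\tau_\C}{\longrightarrow} & K_*(\cA_p).
\end{array}
\end{equation}
For both completions we have $\beta_*\alpha_*=id$ by Theorem \ref{dirac} and $\alpha_*\beta_*=\gamma_*=id$ by Theorem \ref{gamma}. The vertical arrows are thus isomorphisms. Since $\tau_P$ is an isomorphism, so is $\tau_\C$.
\end{proof}

\noindent{\bf Proof of Theorems \ref{main} and \ref{chain}:}
By Lemma \ref{crossed} and Lemma \ref{elementary} b), it suffices to show that a group $G$ as in Theorem \ref{chain} has property (B). Theorem \ref{main} is the case $n=1$, $G_1=\{1\}$.

We use induction on $n$. The case $n=0$ is Lemma \ref{elementary} c). Let $n\geq 1$ and let $N\subset G$ be the preimage of a finite subgroup of $G/G_1$, so that $G_1$ has finite index in $N$. If $n=1$, then $N$ is finitely generated of subexponential growth. If $n\geq 2$, then $N/G_2$ contains $G_1/G_2$ with finite index and is word-hyperbolic, so $N\supset G_2\supset\dots\supset G_n$ is a shorter chain of the same kind. In both cases $N$ has property (B), and Theorem \ref{relative} applies.
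\hfill$\Box$\medskip

\noindent{\bf Proof of Corollary \ref{maincor}:}
For hyperbolic groups the first arrow of (\ref{factor}) is bijective by \cite{La1} and \cite{MY}, and (\ref{compare}) is bijective by Theorem \ref{main}. The reduced $C^*$-crossed product is the case in which $E$ is a Hilbert space and $p=2$.
\hfill$\Box$\medskip

Property (B) imposes no bound on the growth of the homogeneous components. It therefore applies also to the twisted crossed products introduced by Gomez Aparicio \cite{Go}.

\begin{cor}
Let $\Gamma$ be word-hyperbolic, let $A$ be a separable $\Gamma$-$C^*$-algebra, and let $\sigma:\Gamma\to GL(V)$ be a finite dimensional representation, not necessarily unitary. Let $A\rtimes_r^\sigma\Gamma$ be the closed linear span of the elements $au_g\otimes\sigma(g)$ in $(A\rtimes_r\Gamma)\otimes\mathrm{End}(V)$. Then
$$
K_*^{top}(\Gamma,A)\,\simeq\,K_*(A\rtimes_r^\sigma\Gamma).
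$$
\end{cor}

\begin{proof}
Represent $A$ faithfully on a Hilbert space $H$, give $V$ an inner product, and let $A_g=Au_g\otimes\sigma(g)$ act on $\ell^2(\Gamma,H)\otimes V$. The argument of Lemma \ref{crossed} shows that $\cA_2=A\rtimes_r^\sigma\Gamma$. The norm of $\ell^1(\cA)$ is $\sum_g\|\sigma(g)\|\,\|a_g\|$, so this algebra is an unconditional completion in the sense of \cite{La1}. For hyperbolic groups the assembly map into any unconditional completion is bijective \cite{La1}, \cite{MY}. The assertion now follows from property (B).
\end{proof}

\end{document}
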